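# Hölder estimates up to the boundary for stable solutions with arbitrary nonlinearity in dimensions n ≤ 9

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a stable solution of $-\Delta u=f(u)$ in a smooth bounded domain $\Omega\subset\mathbb R^n$, with $u=0$ on $\partial\Omega$. In the optimal range $n\le 9$ we prove
$$\|u\|_{C^\alpha(\overline\Omega)}\le C(\Omega)\|\nabla u\|_{L^2(\Omega)}$$
for every locally Lipschitz $f$. Both $f$ and $u$ may change sign. For general $f$ this was known only in the interior. We also remove convexity from the boundary theorems of Cabré–Figalli–Ros-Oton–Serra and Erneta, and obtain Morrey estimates up to the boundary for $n\ge10$.

## 1. Introduction

Let $n\ge2$ and let $f:\mathbb R\to\mathbb R$ be locally Lipschitz. Put
$$F(s)=\int_0^sf,\qquad f'_-(s)=\liminf_{h\to0}\frac{f(s+h)-f(s)}h .$$
A solution of $-\Delta u=f(u)$ in an open set $U\subset\mathbb R^n$ is *stable* if
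$$Q(\xi):=\int_U|\nabla\xi|^2-f'_-(u)\xi^2\ge0\qquad\text{for all }\xi\in C_c^\infty(U).$$
In a bounded domain $\Omega$ we consider
$$-\Delta u=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
A solution is *classical* if it lies in $C^2(\Omega)\cap C(\overline\Omega)$.

### Previous results

**Interior estimates.** Cabré, Figalli, Ros-Oton and Serra [CFRS] proved $\|u\|_{C^\alpha(B_{1/2})}\le C\|u\|_{L^1(B_1)}$ for $n\le9$ and $f\ge0$. For arbitrary $f$, boundedness was obtained for radial solutions with $n\le 9$ in [CC], and for $n\le4$ in [C1]. Peng, Zhang and Zhou [PZZ1] proved
$$[u]_{C^\alpha(B_{1/2})}\le C\|\nabla u\|_{L^2(B_1)} \tag{1.2}$$
for arbitrary $f$ and $n\le5$. Huang, Zhou and Zou [HZZ] recently extended (1.2) to $n\le9$. They also obtained interior Morrey estimates for $n\ge10$, and interior regularity of weak solutions for convex $f$.

**Boundary estimates.** For $n\le9$, the estimate $\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$ is known when $f$ is *nonnegative, nondecreasing and convex*. It is due to [CFRS] in $C^3$ domains and to Erneta [E] in $C^{1,1}$ domains. In convex domains, moving planes give an $L^\infty$ bound assuming only $f\ge0$ [CFRS].

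Cabré [C2, §3.5.5] lists as open whether the three hypotheses can be relaxed. Peng, Zhang and Zhou [PZZ1, Remark 1.4(iii)] ask, already for $n\le5$, whether global Hölder regularity holds without $f\ge0$. A forthcoming paper on boundary regularity is announced in [HZZ] without a statement of results; I have not seen it.

### New results

In Theorems 1 and 2 we assume one of the following:

- **(a)** $\Omega$ is of class $C^{2,1}$;
- **(b)** $\Omega$ is of class $C^{1,1}$ and $u\ge0$.

**Theorem 1.** *For $2\le n\le9$ there is $\alpha=\alpha(n)>0$ for which the following holds. Set*
$$a=n-2+2\alpha\quad(n\le9),\qquad a=2+2\sqrt{n-1}\quad(n\ge10).$$
*Let $f$ be any locally Lipschitz function, $z\in\overline\Omega$ and $0<R\le R_0(\Omega)$. Let $u\in C^2(\Omega\cap B_R(z))\cap C(\overline\Omega\cap B_R(z))$ be a stable solution in $\Omega\cap B_R(z)$ that vanishes on $\partial\Omega\cap B_R(z)$. Then*
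$$\int_{\Omega\cap B_\rho(z)}|\nabla u|^2\le C(n)\Big(\frac\rho R\Big)^a\int_{\Omega\cap B_R(z)}|\nabla u|^2\qquad(0<\rho\le R). \tag{1.3}$$
*In particular, if $n\le9$, every classical stable solution of (1.1) satisfies*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C(\Omega)\|\nabla u\|_{L^2(\Omega)}. \tag{1.4}$$

The special case $B_R(z)\subset\Omega$ gives the interior estimate (1.2) of [PZZ1, HZZ].

**Theorem 2.** *Let $n\le9$ and let $u$ be a classical stable solution of (1.1). Put $t_u=2\|u\|_{L^1(\Omega)}/|\Omega|$. Then*
$$\|u\|_{C^\alpha(\overline\Omega)}+\|\nabla u\|_{L^2(\Omega)}\le C(\Omega)\Big(\|u\|_{L^1(\Omega)}+\|f(u)^-\|_{L^1(\Omega)}+\big(\max_{|s|\le t_u}F(s)\big)^{1/2}\Big). \tag{1.5}$$
*If $f$ is nondecreasing, the last term can be omitted. In particular, if $\Omega$ is $C^{1,1}$ and $f$ is nonnegative and nondecreasing, but not necessarily convex, then*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}. \tag{1.6}$$

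**Corollary 3.** *Let $n\le9$, let $\Omega$ be $C^{1,1}$, and suppose $f(s)/s\to+\infty$ as $s\to+\infty$. For $\lambda$ in a compact subset of $(0,\infty)$, the nonnegative classical stable solutions of $-\Delta u=\lambda f(u)$, $u|_{\partial\Omega}=0$, are uniformly bounded in $C^\alpha(\overline\Omega)$. In particular, the extremal solution of the Gelfand problem is bounded for every positive, nondecreasing, superlinear $f\in C^1$. Neither $f$ nor $\Omega$ need be convex.*

**Theorem 4.** *Let $n\le9$, let $\Omega$ be $C^{2,1}$, and let $f$ be convex, with no sign or monotonicity assumption. Let $u\in H_0^1(\Omega)$ be a stable distributional solution of (1.1) with $f(u),f'_-(u)\in L^1_{\rm loc}(\Omega)$. Then $u$ is classical and satisfies (1.4).*

Theorems 1 and 4 answer the two global regularity questions of [PZZ1], for all $n\le9$. As for Cabré's question, all three hypotheses can be dropped in (1.4), and convexity can be dropped in (1.6).

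**Sharpness.** Estimate (1.4) fails for $n\ge10$. In those dimensions the minimal solutions of $-\Delta u=\lambda e^u$ in $B_1$ have bounded energy and increase to $-2\log|x|$ (see [D]).

Monotonicity cannot be dropped in (1.6), and so the last term of (1.5) cannot be dropped in general. Take $f_k(s)=k^2(1-s)^+$, which is nonnegative and convex. Let $u_k=1-v_k$, where $\Delta v_k=k^2v_k$ and $v_k|_{\partial\Omega}=1$. Then $u_k$ is a stable solution of (1.1), $0\le u_k\le1$, and $u_k\to1$ locally uniformly in $\Omega$. Hence $[u_k]_{C^\alpha(\overline\Omega)}\to\infty$.

### Method

As in [CFRS], we test stability with a weighted dilation derivative $c\approx x\cdot\nabla u$. We keep the resulting value of $Q$ and write it as the integral of a nonnegative density. This density controls $\Delta u$ in $H^{-1}$ on every interior ball, up to an arbitrarily small multiple of the energy (Proposition 7).

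That inequality is scale invariant and independent of the centre of dilation. Using Hardy's inequality, it can therefore be summed over a Whitney cover, and this carries the argument to the boundary. In case (a), no Hessian estimate at the boundary is needed.

The proof of Proposition 7 shares three ingredients with the interior rigidity argument of [HZZ]: a divergence representation of the reaction term, the weak $(1,1)$ inequality, and the field $|\nabla u|\nabla u$. No result of [HZZ] or [PZZ1] is used.

Repeated indices are summed, and $u_i=\partial_iu$. In Sections 2–5, $C$ depends only on $n$ unless indicated.

## 2. Preliminaries

Let $u\in C^2(U)$ be a stable solution. Put $V=f'_-(u)\in L^\infty_{\rm loc}(U)$ and $L=\Delta+V$. Since $\nabla(f(u))=V\nabla u$ a.e., we have $u\in W^{3,p}_{\rm loc}(U)$ for all $p<\infty$, and
$$Lu_i=0,\qquad L\big((x+e)\cdot\nabla u\big)=2\Delta u\quad\text{for every }e\in\mathbb R^n \tag{2.1}$$
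(see [CFRS, Lemma A.3]).

Stability gives a positive $\phi\in W^{2,p}_{\rm loc}(U)\cap C^1(U)$ with $L\phi=0$. This is the Allegretto–Piepenbrink theorem. To obtain $\phi$, exhaust each component of $U$ by smooth subdomains, on which $-L$ has positive first eigenvalue. Solve $L\phi_j=0$ with boundary value $1$, normalize at a point, and use Harnack's inequality.

Given such a $\phi$, define
$$\mathcal Dv=\nabla v-v\nabla\log\phi,\qquad\text{so that}\qquad\mathcal D(\psi v)=\psi\,\mathcal Dv+v\nabla\psi .$$
Since $\Delta\log\phi+|\nabla\log\phi|^2=-V$, integration by parts gives
$$\int\mathcal Dv\cdot\mathcal D\xi=\int\nabla v\cdot\nabla\xi-Vv\xi \tag{2.2}$$
for $v\in H^1_{\rm loc}(U)$ and compactly supported $\xi\in H^1(U)$. If $V$ is bounded, density and Fatou's lemma give
$$\int_U|\mathcal D\xi|^2\le Q(\xi)\qquad\text{for all }\xi\in H^1_0(U). \tag{2.3}$$

Write $w=|\nabla u|$. On $\{w>0\}$ set
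$$\nu=\frac{\nabla u}w,\qquad\mathcal A=|(I-\nu\otimes\nu)D^2u|=w|D\nu|,\qquad S=D^2u-\Delta u\,\nu\otimes\nu .$$
On $\{w=0\}$, where $D^2u=0$ a.e., set these quantities equal to zero. Using an orthonormal basis containing $\nu$, one sees that
$$\operatorname{tr}S=0,\qquad|S|\le C\mathcal A. \tag{2.4}$$

Let $\mathcal H$ be the class of positively $1$-homogeneous functions on $\mathbb R^n$ that are smooth away from $0$. The first inequality below is that of Sternberg and Zumbrun [SZ].

**Lemma 5.** *For $G\in\mathcal H$ and $\eta\in C_c^{0,1}(U)$,*
$$\int\mathcal A^2\eta^2\le\int w^2|\nabla\eta|^2,\qquad\int|\mathcal D(G(\nabla u))|^2\eta^2\le C_G\int w^2|\nabla\eta|^2 .$$

*Proof.* Write $G_i=\partial_{p_i}G$. Test $Lu_i=0$ with the Lipschitz function $(GG_i)(\nabla u)\eta^2$ and sum over $i$. Since $G_i(p)p_i=G(p)$, this gives
$$Q\big(G(\nabla u)\eta\big)=\int G(\nabla u)^2|\nabla\eta|^2-\int_{\{w>0\}}\eta^2(GG_{ij})(\nabla u)\,\nabla u_i\cdot\nabla u_j .$$
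For $G(p)=|p|$ the last integrand is $\eta^2\mathcal A^2$, so stability gives the first inequality.

For general $G$, the symmetric matrix $(GG_{ij})(p)$ is bounded and annihilates $p$. The last integrand is therefore at most $C_G\eta^2\mathcal A^2$ in absolute value. Thus $Q(G(\nabla u)\eta)\le C_G\int w^2|\nabla\eta|^2$. The second inequality now follows from (2.2) and the product rule. ∎

## 3. A local inequality for the Laplacian

The next lemma is a form of Allard's strong constancy lemma [A]; see also [DDG]. We include the proof.

**Lemma 6.** *Let $B$ be a ball. Suppose that $\rho_k\ge0$ and*
$$\partial_j\rho_k=g_k^j+\partial_lH_k^{jl}\quad\text{in }B\qquad(j=1,\dots,n),$$
*where all functions lie in $L^2_{\rm loc}(B)$. If $\rho_k$ and $g_k$ are bounded in $L^1(B)$ and $H_k\to0$ in $L^1(B)$, then $(\rho_k)$ is precompact in $L^1_{\rm loc}(B)$.*

*Proof.* Multiplying $\rho_k$ by a nonnegative cutoff preserves the form of the hypotheses. So we may assume that all functions are compactly supported and lie in $L^2(\mathbb R^n)$.

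Let $\mathcal J\in W^{1,1}(\mathbb R^n)$ be the kernel of $(1-\Delta)^{-1}$. Then $\rho_k=\sigma_k+\tau_k$, where
$$\sigma_k=\mathcal J*\rho_k-\partial_j\mathcal J*g_k^j,\qquad\tau_k=-\partial_j\partial_l(1-\Delta)^{-1}H_k^{jl}.$$
By the Kolmogorov–Riesz theorem, $(\sigma_k)$ is precompact in $L^1_{\rm loc}$. Clearly $\tau_k\to0$ in distributions. By the weak $(1,1)$ inequality for Mikhlin multipliers, $\tau_k\to0$ in measure as well.

Since $\rho_k\ge0$, we have $\tau_k^-\le|\sigma_k|$. Vitali's theorem then gives $\tau_k^-\to0$ in $L^1_{\rm loc}$. Hence, for $0\le\psi\in C_c^\infty$,
$$\int|\tau_k|\psi=\int\tau_k\psi+2\int\tau_k^-\psi\to0 .\qquad∎$$

Write $\|g\|_{H^{-1}(B)}=\sup\{\int g\xi:\ \xi\in H_0^1(B),\ \|\nabla\xi\|_{L^2}\le1\}$.

**Proposition 7.** *For every $\delta>0$ there is $K=K(n,\delta)$ with the following property. For every stable solution $u\in C^2(U)$, every choice of $\phi$, every ball $B_{2\ell}(z)\Subset U$ and every $e\in\mathbb R^n$,*
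$$\|\Delta u\|_{H^{-1}(B_\ell(z))}^2\le\delta\int_{B_{2\ell}(z)}w^2+K\int_{B_{2\ell}(z)}\big|\mathcal D\big((x+e)\cdot\nabla u\big)\big|^2 .$$

*Proof.* Since $f$ and $e$ are arbitrary, the statement is invariant under translations, dilations, and multiplication of $u$ by a positive constant. Take $z=0$ and $\ell=1$, and note that $\|\Delta u\|_{H^{-1}(B_1)}\le\|w\|_{L^2(B_1)}$.

If the statement fails for some $\delta$, there are stable solutions $u^k$, with their own $f^k,\phi^k,e^k$, such that $c^k=(x+e^k)\cdot\nabla u^k$ satisfies
$$\|\nabla u^k\|_{L^2(B_2)}=1,\qquad\|\mathcal Dc^k\|_{L^2(B_2)}\to0,\qquad\|\Delta u^k\|^2_{H^{-1}(B_1)}\ge\delta. \tag{3.1}$$
Let $B=B_{3/2}$. By Lemma 5 and (2.4), along a subsequence $S^k\rightharpoonup S^\infty$ in $L^2(B)$, and $\operatorname{tr}S^\infty=0$.

*Step 1: the gradients converge strongly.* For $G\in\mathcal H$ and $\psi\in C_c^\infty(B)$, use (2.2) with $v=c^k$ and $\xi=G(\nabla u^k)\psi$. By (2.1),
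$$2G(\nabla u^k)\Delta u^k=\operatorname{div}\big(G(\nabla u^k)\,\mathcal Dc^k\big)-\mathcal Dc^k\cdot\mathcal D\big(G(\nabla u^k)\big). \tag{3.2}$$
By (3.1) and Lemma 5, both the field under the divergence and the last term tend to $0$ in $L^1(B)$.

Let $\Phi$ be positively $2$-homogeneous and smooth away from $0$. Then $G^j(p)=\Phi(p)p_j/|p|^2$ belongs to $\mathcal H$. The definition of $S$ and Euler's identity give
$$\partial_j\big(\Phi(\nabla u^k)\big)=\Phi_i(\nabla u^k)S^k_{ij}+2G^j(\nabla u^k)\Delta u^k. \tag{3.3}$$
The first term on the right is bounded in $L^1(B)$. By (3.2), Lemma 6 applies to $\Phi(\nabla u^k)$ whenever $\Phi\ge0$.

Take $\Phi=|p|^2$ and $\Phi=|p|^2+|p|p_m$ for $m=1,\dots,n$, and put $\Psi(p)=|p|p$. Along a subsequence, $\Psi(\nabla u^k)$ converges in $L^1_{\rm loc}(B)$. Since $|p-q|^2\le2|\Psi(p)-\Psi(q)|$, it follows that $\nabla u^k\to\nabla v$ in $L^2_{\rm loc}(B)$ for some $v\in H^1_{\rm loc}(B)$.

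*Step 2: the limit is harmonic.* Pass to the limit in (3.3) for the components of $\Psi$. The last term tends to zero in distributions by (3.2). Therefore $\Psi(\nabla v)\in W^{1,1}_{\rm loc}(B)$ and
$$\partial_j\big(\Psi(\nabla v)\big)=(\partial_{p_i}\Psi)(\nabla v)\,S^\infty_{ij}.$$

Choose a smooth $h$ with $h=0$ on $[0,1]$ and $h=1$ on $[2,\infty)$. For $t>0$ let $T_t(p)=h(|p|/t)p$. The map $T_t\circ\Psi^{-1}$ is $C^1$ with bounded derivative, so the chain rule gives
$$\partial_j\big(T_t(\nabla v)\big)=(\partial_{p_i}T_t)(\nabla v)\,S^\infty_{ij}.$$
Because $S^\infty$ is trace free,
$$|\operatorname{div}T_t(\nabla v)|\le C|S^\infty|\,\mathbf 1_{\{t\le|\nabla v|\le2t\}}.$$
As $t\to0$, the right side tends to $0$ in $L^1(B)$, while $T_t(\nabla v)-\nabla v\to0$ uniformly. Thus $\Delta v=0$.

It follows that $\|\Delta u^k\|_{H^{-1}(B_1)}\le\|\nabla u^k-\nabla v\|_{L^2(B_1)}\to0$, contradicting (3.1). ∎

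## 4. The dilation test function near the boundary

In this section and the next we work in one of two model situations.

- **Interior model.** Here $U=B_2$, and we put $\kappa=0$ and $Y=0$.
- **Boundary model.** Here $U=B_2\cap\{x_n>\gamma(x')\}$, where $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|D^2\gamma|\le\kappa\le\frac12$. The solution vanishes on $\Gamma=B_2\cap\{x_n=\gamma(x')\}$. In case (a) we also assume $|D^3\gamma|\le\kappa$, and in case (b) we assume $u\ge0$. We put $Y=(x'\cdot\nabla\gamma-\gamma)e_n$.

In both models $u\in C^2(U)\cap C(\overline U)$ is a stable solution, so $V$ is bounded. Write $U_\rho=U\cap B_\rho$, $r=|x|$ and $u_r=x\cdot\nabla u/r$. By linear theory [GT, Chapter 9], $u\in W^{2,p}(U_{3/2})\cap C^1(\overline{U_{3/2}})$ for all $p<\infty$. We use this only qualitatively. In particular, $Lu_i=0$ can be tested with functions in $H_0^1(U_{3/2})$.

Set
$$X=x+Y,\qquad c=X\cdot\nabla u .$$
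The field $X$ is tangent to $\Gamma$, so $c=0$ on $\Gamma$. Moreover,
$$|Y|\le C\kappa r^2,\qquad|DY|\le C\kappa r,\qquad\text{and in case (a)}\quad|D^2Y|\le C\kappa. \tag{4.1}$$

In the next two lemmas, $\eta$ is a Lipschitz function supported in $\overline{B_1}$. It need not vanish on $\Gamma$. The first lemma is used only in case (b). Its test function $\xi$ comes from [CFRS].

**Lemma 8.** *In the boundary model with $u\ge0$,*
$$\int_U\mathcal A^2\eta^2\le C\int_Uw^2(|\nabla\eta|^2+\eta^2).$$

*Proof.* Let $N=(-\nabla\gamma,1)/\sqrt{1+|\nabla\gamma|^2}$. This is a unit field with $|DN|\le C$. Since $u\ge0$, we have $\nabla u=wN$ on $\Gamma$. Hence
$$\xi=\eta\,(w-N\cdot\nabla u),\qquad\zeta=\eta^2\big(\nabla u+(N\cdot\nabla u-2w)N\big)$$
belong to $H_0^1(U_{3/2})$. Also $\zeta\cdot\nabla u=\xi^2$. Testing $Lu_i=0$ with $\zeta^i$ gives
$$0\le Q(\xi)=\int_U|\nabla\xi|^2-\nabla u_i\cdot\nabla\zeta^i. \tag{4.2}$$
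The integrand vanishes a.e. on $\{w=0\}$. On $\{w>0\}$ put
$$\sigma=N\cdot\nu,\qquad g=\eta(1-\sigma),\qquad\tau=\eta^2(\sigma-2)(N-\sigma\nu).$$
Then $\xi=wg$, $\zeta=w(g^2\nu+\tau)$ and $\tau\cdot\nu=0$. Substitute $\nabla u_i=\nu^i\nabla w+w\nabla\nu^i$. All terms containing $\nabla w$ cancel, and the integrand in (4.2) becomes
$$w^2\big(|\nabla g|^2-g^2|D\nu|^2-\nabla\nu^i\cdot\nabla\tau^i\big).$$

Let $\beta=N^i\nabla\nu^i$. The terms in the bracket in which both derivatives fall on $\nu$ add up to
$$\eta^2\Big(|\beta|^2-(1-\sigma)^2|D\nu|^2-|\beta|^2+\sigma(\sigma-2)|D\nu|^2\Big)=-\eta^2|D\nu|^2 .$$
The remaining terms are bounded by $C|\eta||D\nu|(|\nabla\eta|+|\eta|)+C(|\nabla\eta|^2+\eta^2)$. Young's inequality and (4.2) finish the proof. ∎

**Lemma 9.** *In both models,*
$$\begin{aligned}Q(c\eta)\le{}&\int_U r^2u_r^2|\nabla\eta|^2+2ru_r\nabla u\cdot\nabla(\eta^2)-w^2\big((n-2)\eta^2+x\cdot\nabla(\eta^2)\big)\\&+C\kappa\int_Uw^2\,r\,(\eta^2+r^2|\nabla\eta|^2).\end{aligned}$$

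*Proof.* Call a term an *error* if its absolute value has a bound of the form of the last line. Let $Z=\eta X$ and $\xi=Z\cdot\nabla u=c\eta\in H_0^1(U_{3/2})$. Put
$$W_{ijk}=u_iu_{jk}-u_ju_{ik}=\partial_j(u_iu_k)-\partial_i(u_ju_k).$$
Test $Lu_i=0$ with $Z^i\xi$. Since $W_{ijk}$ is antisymmetric in $i,j$, we obtain
$$Q(\xi)=\int_U\nabla Z^i\cdot(u_i\nabla\xi-\xi\nabla u_i)=\int_U|u_i\nabla Z^i|^2+\int_U\eta^2X^j(\delta_{ik}+\partial_kY^i)W_{ijk}. \tag{4.3}$$
By (4.1), up to an error, the first integral on the right is
$$\int_U r^2u_r^2|\nabla\eta|^2+ru_r\nabla u\cdot\nabla(\eta^2)+\eta^2w^2 .$$

For Lipschitz $M^{ijk}$ supported in $\overline{B_1}$, integration by parts gives
$$\int_UM^{ijk}W_{ijk}=\int_U\big(u_j\partial_iM^{ijk}-u_i\partial_jM^{ijk}\big)u_k. \tag{4.4}$$
There is no boundary term, because $\nabla u$ is normal to $\Gamma$. For $M^{ijk}=\eta^2X^j\delta_{ik}$, the right side of (4.4) is, up to an error,
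$$\int_U ru_r\nabla u\cdot\nabla(\eta^2)-w^2\big((n-1)\eta^2+x\cdot\nabla(\eta^2)\big).$$
These two contributions add up to the main term in the statement.

It remains to show that $\mathcal R=\int_U\eta^2X^j\partial_kY^i\,W_{ijk}$ is an error. In case (a), this follows from (4.1) and (4.4) with $M^{ijk}=\eta^2X^j\partial_kY^i$.

In case (b), note that $W_{ijk}=w^2(\nu^i\partial_k\nu^j-\nu^j\partial_k\nu^i)$, so $|W|\le2w\mathcal A$. Therefore
$$|\mathcal R|\le C\kappa\int_U\eta^2r^2w\mathcal A\le C\kappa\int_U\eta^2(rw^2+r^3\mathcal A^2).$$
Now apply Lemma 8 with $r^{3/2}\eta$ in place of $\eta$. ∎

## 5. Proof of Theorem 1

### Coercivity on annuli

For $0<t\le\frac18$ let
$$A_t=U\cap\{t<r<2t\},\qquad A_t^*=U\cap\{t/4<r<4t\}.$$

**Lemma 10.** *For every $\varepsilon>0$ there are $\kappa_\varepsilon>0$ and $K_\varepsilon$, depending only on $n$ and $\varepsilon$, such that in both models, if $\kappa\le\kappa_\varepsilon$,*
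$$\int_{A_t}w^2\le\varepsilon\int_{A_t^*}w^2+K_\varepsilon\int_{A_t^*}\big(|\mathcal Dc|^2+u_r^2\big).$$

*Proof.* In this proof $\|\cdot\|$ is the norm of $L^2(A_t^*)$. Let $m$ be the mean of $u$ over $A_t^*$ in the interior model, and let $m=0$ in the boundary model. Poincaré's inequality gives $\|u-m\|\le Ct\|w\|$. In the boundary model it is applied to the zero extension of $u$, which vanishes on a fixed fraction of the full annulus.

Let $\chi(r)$ be a cutoff equal to $1$ on $[t,2t]$, supported in $(t/2,3t)$, with $|\chi'|\le C/t$. Then $\psi=(u-m)\chi^2$ lies in $H_0^1(A_t^*)$, and
$$\int w^2\chi^2=-\int\psi\Delta u-2\int(u-m)\chi\chi'u_r\le\Big|\int\psi\Delta u\Big|+C\|w\|\|u_r\|. \tag{5.1}$$

Let $d_*=\operatorname{dist}(\cdot,\partial A_t^*)$. On the support of $\psi$ we have $Cd_*\ge t$ in the interior model, and $Cd_*\ge\min\{t,\,x_n-\gamma(x')\}$ in the boundary model. The Poincaré bound and Hardy's inequality on vertical lines therefore give
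$$\|\nabla\psi\|+\|\psi/d_*\|\le C\|w\|.$$

Take a Whitney cover of $A_t^*$ by balls $B^j=B_{\ell_j}(z_j)$ with $\ell_j=d_*(z_j)/8$, such that the balls $4B^j\Subset A_t^*$ have overlap at most $C$. Take a partition of unity $\theta_j\in C_c^\infty(B^j)$ with $|\nabla\theta_j|\le C/\ell_j$. Then
$$\Big|\int\psi\Delta u\Big|\le\sum_j\|\Delta u\|_{H^{-1}(B^j)}\|\nabla(\theta_j\psi)\|\le C\|w\|\Big(\sum_j\|\Delta u\|_{H^{-1}(B^j)}^2\Big)^{1/2}. \tag{5.2}$$

On $B^j$ apply Proposition 7 with $e=Y(z_j)$. We have
$$\mathcal D\big((x+e)\cdot\nabla u\big)=\mathcal Dc-u_i\nabla Y^i-(Y^i-e^i)\mathcal Du_i .$$
On $2B^j$ we have $|DY|\le C\kappa$ and $|Y-e|\le C\kappa\ell_j$. Lemma 5 with $G(p)=p_i$ gives
$$\int_{2B^j}|\mathcal Du_i|^2\le C\ell_j^{-2}\int_{4B^j}w^2 .$$
Summing over $j$, with $K=K(n,\delta)$,
$$\sum_j\|\Delta u\|_{H^{-1}(B^j)}^2\le C(\delta+K\kappa^2)\|w\|^2+CK\|\mathcal Dc\|^2 .$$
If $K\kappa^2\le\delta$, then (5.1) and (5.2) yield
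$$\int_{A_t}w^2\le C\sqrt\delta\,\|w\|^2+C\|w\|\big(\sqrt K\|\mathcal Dc\|+\|u_r\|\big).$$
Choose $\delta$ with $C\sqrt\delta\le\varepsilon/2$ and use Young's inequality. ∎

### Energy decay in the models

**Proposition 11.** *There are $\kappa_0(n)>0$ and an exponent $a$ as in Theorem 1 such that in both models, if $\kappa\le\kappa_0$,*
$$\int_{U_\rho}w^2\le C\rho^aE_1\quad(0<\rho\le1),\qquad\text{where }E_1=\int_{U_1}w^2 .$$

*Proof.* Let $0<a<n$ and $0<\rho\le\frac12$. Apply Lemma 9 with $\eta_\rho=\max\{r,\rho\}^{-a/2}\zeta$, where $\zeta\in C_c^\infty(B_1)$ is a fixed cutoff equal to $1$ on $B_{1/2}$. This gives
$$\begin{aligned}Q(c\eta_\rho)+\frac{n-2}{\rho^a}\int_{U_\rho}w^2&+\int_{U_{1/2}\setminus U_\rho}\Big((n-2-a)w^2+\frac{a(8-a)}4u_r^2\Big)r^{-a}\\&\le CE_1+C\kappa\int_{U_{1/2}}w^2r^{1-a}.\end{aligned} \tag{5.3}$$
The constants here and below are independent of $a\in(0,n)$.

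*Case $3\le n\le9$.* Let $a=n-2+2\alpha$, with $0<\alpha\le\frac14$ to be chosen. Then $1\le a\le\frac{15}2$, so $a(8-a)/4\ge\frac12$. Put
$$I=\int_{U_{1/2}}w^2r^{-a},\qquad J=\int_{U_{1/2}}\big(|\mathcal Dc|^2+u_r^2\big)r^{-a}.$$
Since $w$ is bounded on $U_{1/2}$ and $a<n$, $I$ is finite. Use (2.3) in (5.3) and let $\rho\to0$:
$$\int_{U_{1/2}}|\mathcal D(cr^{-a/2})|^2+\tfrac12u_r^2r^{-a}\le CE_1+(2\alpha+C\kappa)I .$$
By the product rule and the bound $|c|/r\le|u_r|+C\kappa w$, it follows that
$$J\le CE_1+C(\alpha+\kappa)I. \tag{5.4}$$

Next multiply the inequality of Lemma 10 by $t^{-a}$ and sum over $t=2^{-k}$, $k\ge3$. The sets $A_t$ cover $U_{1/4}$ up to a null set. The sets $A_t^*$ lie in $U_{1/2}$ and have bounded overlap. Hence
$$I\le CE_1+C\varepsilon I+CK_\varepsilon J .$$
Fix $\varepsilon=\varepsilon(n)$ with $C\varepsilon\le\frac12$. For $\kappa\le\kappa_\varepsilon$, (5.4) now gives
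$$I\le CE_1+C(\alpha+\kappa)I,$$
with $C$ independent of $\alpha$ and $\kappa$. Choosing $\alpha$ and $\kappa_0$ small gives $I\le CE_1$, which implies the claim.

*Case $n=2$.* Add a variable on which $u$ and $\gamma$ do not depend. This produces a three-dimensional model, and stability is preserved by Fubini's theorem. The case $n=3$ gives $\rho\int_{U_{\rho/2}}w^2\le C\rho^{1+2\alpha}E_1$, as required.

*Case $n\ge10$* (compare [PZZ2]). Let $a=2+2\sqrt{n-1}$. Then $a\le n-2$ and $a(8-a)/4=-(n-2-a)$. The bracket in (5.3) thus equals $(n-2-a)(w^2-u_r^2)\ge0$.

The number $M=\sup_{\rho\le1/2}\rho^{-a}\int_{U_\rho}w^2$ is finite, and a dyadic sum gives $\int_{U_{1/2}}w^2r^{1-a}\le CM$. So (5.3) yields $M\le CE_1+C\kappa M$. For small $\kappa$ we get $M\le CE_1$. ∎

### Conclusion

Choose $R_0(\Omega)$ so small that the following holds for all $y\in\partial\Omega$ and $R\le R_0$: after a rigid motion and a dilation by $3/R$, the set $\Omega\cap B_{2R/3}(y)$ is a boundary model with $\kappa\le\kappa_0$. Proposition 11 then gives (1.3) when $z\in\partial\Omega$, and also when $B_R(z)\subset\Omega$.

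In the remaining case, let $y$ be a boundary point nearest to $z$. Put
$$\Theta(z,\rho)=\rho^{-a}\int_{\Omega\cap B_\rho(z)}w^2,\qquad s=\max\{\rho,|z-y|\}\le R .$$
Then $\Theta(z,\rho)\le C\Theta(z,s)$, either trivially or by the interior case. If $s\ge R/4$ we are done. Otherwise
$$\Theta(z,s)\le C\Theta(y,2s)\le C\Theta(y,R/2)\le C\Theta(z,R).$$
This proves (1.3).

If $n\le9$ and $u$ solves (1.1), extend $u$ by zero. By (1.3),
$$\int_{B_\rho(z)}|\nabla u|^2\le C(\Omega)\rho^{n-2+2\alpha}\|\nabla u\|_{L^2(\Omega)}^2$$
for every ball in $\mathbb R^n$. Morrey's Dirichlet growth theorem [GT, Theorem 7.19] gives (1.4). ∎

## 6. Proofs of Theorem 2 and Corollary 3

Constants may now depend on $\Omega$. Let $\mu_1$ and $\varphi_1>0$ be the first Dirichlet eigenvalue and eigenfunction of $\Omega$.

*Proof of Theorem 2.* Let $d=\operatorname{dist}(\cdot,\partial\Omega)$, and let $\Sigma\subset\Omega$ be any measurable set with $|\Sigma|\ge|\Omega|/2$. Put
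$$E=\|\nabla u\|_{L^2(\Omega)},\qquad\mathcal N=\|u\|_{L^1(\Omega)}+\|f(u)^-\|_{L^1(\Omega)},\qquad T=\int_\Sigma\sqrt{F(u)^+}.$$
We show that $E\le C(\mathcal N+T)$.

*Step 1: $F(u)$ is close to a constant.* The function $P=\frac12w^2+F(u)$ satisfies $\nabla P=S\nabla u$. Lemma 5 with $\eta=(d-\epsilon)^+$ and $\epsilon\to0$ gives $\int\mathcal A^2d^2\le E^2$. By (2.4), $\int d\,|\nabla P|\le CE^2$.

In a bounded Lipschitz domain one has the weighted Poincaré inequality [BS]
$$\min_{m\in\mathbb R}\|P-m\|_{L^1(\Omega)}\le C\|d\,\nabla P\|_{L^1(\Omega)}.$$
Hence, for some constant $m$,
$$\int_\Omega|F(u)-m|\le CE^2. \tag{6.1}$$
Integrating $\sqrt{m^+}\le|F(u)-m|^{1/2}+\sqrt{F(u)^+}$ over $\Sigma$ gives $\sqrt{m^+}\le C(E+T)$.

*Step 2: bounds for $f(u)$.* Let $\mathbf n$ be the outer normal, and fix a smooth field $Z$ with $Z\cdot\mathbf n\ge\frac12$ on $\partial\Omega$. The Pohozaev identity reads
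$$\int_{\partial\Omega}\big(\tfrac12w^2-m\big)Z\cdot\mathbf n=\int_\Omega u_iu_j\partial_iZ^j-\big(\tfrac12w^2-F(u)+m\big)\operatorname{div}Z .$$
By (6.1), $\int_{\partial\Omega}w^2\le C(E^2+m^+)$. Therefore
$$\int_\Omega|f(u)|=-\int_\Omega\Delta u+2\int_\Omega f(u)^-\le\int_{\partial\Omega}w+2\mathcal N\le C(E+T+\mathcal N). \tag{6.2}$$
For $\delta>0$, take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $\{d>\delta\}$. Then
$$\int_{\{d>\delta\}}|f(u)|\le-\int_\Omega u\Delta\chi+2\int_\Omega f(u)^-\le C_\delta\,\mathcal N. \tag{6.3}$$

*Step 3: absorption.* By (1.4), $|u|\le CEd^\alpha$. Split $\Omega$ at $d=\delta$ and use (6.2) and (6.3):
$$E^2=\int_\Omega uf(u)\le C\delta^\alpha E(E+T+\mathcal N)+C_\delta E\,\mathcal N .$$
Choosing $\delta=\delta(\Omega)$ small gives $E\le C(\mathcal N+T)$.

By Chebyshev's inequality we may take $\Sigma=\{|u|\le t_u\}$. Together with (1.4), this proves (1.5).

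If $f$ is nondecreasing, then $F$ is convex, so $F(s)\le sf(s)$ for all $s$. Take $\Sigma=\{d>\delta_0\}$ with $\delta_0=\delta_0(\Omega)$ small. By the Cauchy–Schwarz inequality and (6.3),
$$T\le\|u\|_{L^1(\Omega)}^{1/2}\|f(u)\|_{L^1(\Sigma)}^{1/2}\le C\mathcal N .$$
Finally, if $f\ge0$ then $u\ge0$. So (b) holds in any $C^{1,1}$ domain, and (1.6) follows. ∎

*Proof of Corollary 3.* There is $K_0$ such that $\lambda f(s)\ge2\mu_1s-K_0$ for all $s\ge0$ and all $\lambda$ in the compact set. From
$$\mu_1\int u\varphi_1=\int\lambda f(u)\varphi_1$$
we get uniform bounds, first for $\int u\varphi_1$ and then for $\int|\lambda f(u)|\varphi_1$.

Let $-\Delta\vartheta=1$ in $\Omega$ with $\vartheta=0$ on $\partial\Omega$. By Hopf's lemma $\vartheta\le C\varphi_1$, so $\int u=\int\lambda f(u)\vartheta$ is uniformly bounded. Also $(\lambda f(u))^-\le K_0$. Estimate (1.5) now gives the uniform Hölder bound.

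The extremal solution is the increasing limit, as $\lambda\uparrow\lambda^*<\infty$, of the minimal solutions, which are classical and stable [D]. It therefore inherits the bound. ∎

## 7. Proof of Theorem 4

We use monotone iteration and the usual uniqueness argument for convex nonlinearities; compare [CFRS, Proposition 4.2] and [PZZ1].

The convex function $f$ lies above an affine function. Hence $u\ge-M$ for some $M$, by [GT, Theorem 8.15]. Let $b=f'_-(-M)$, and replace $f$ on $(-\infty,-M]$ by its affine continuation of slope $b$. This changes neither $f(u)$ nor $f'_-(u)$. Now
$$f(s)=bs+g(s),$$
where $g$ is convex and nondecreasing, and $g\ge g_0:=g(-M)$. By Fatou's lemma, stability extends to all test functions in $H_0^1(\Omega)$.

If $f'_-(u)$ is essentially bounded, then $|f(u)|\le C(1+|u|)$. Linear theory then shows that $u$ is classical, and Theorem 1 applies. Suppose, for a contradiction, that $f'_-(u)$ is unbounded.

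Testing stability with $\varphi_1$ gives $b<\mu_1$. So
$$\langle v_1,v_2\rangle=\int\nabla v_1\cdot\nabla v_2-bv_1v_2$$
is an equivalent scalar product on $H_0^1(\Omega)$, and $-\Delta-b$ satisfies the maximum principle.

For large $k$ let $g_k=\min\{g,k\}$. With zero boundary values, define
$$v^0=(-\Delta-b)^{-1}g_0,\qquad v^{j+1}=(-\Delta-b)^{-1}g_k(v^j).$$
By induction, $v^j\le v^{j+1}\le u$. Since $g_k$ is bounded and Lipschitz, the $v^j$ converge to a classical solution $v_k\le u$ of $-\Delta v_k=bv_k+g_k(v_k)$. This solution is stable, because
$$(g_k)'_-(v_k)\le g'_-(v_k)\le g'_-(u).$$
Moreover,
$$\langle v_k,u-v_k\rangle=\int g_k(v_k)(u-v_k)\ge g_0\int(u-v_k),$$
so $(v_k)$ is bounded in $H_0^1(\Omega)$. By Theorem 1 it is bounded in $L^\infty(\Omega)$. For $k$ large, $v=v_k$ is therefore a bounded solution of $-\Delta v=f(v)$ with $v\le u$.

Put $\omega=u-v\ge0$. Then $(-\Delta-b)\omega=g(u)-g(v)\ge0$. Take $\omega_j\in C_c^\infty(\Omega)$ converging to $\omega$ in $H_0^1(\Omega)$, and test this equation with $\min\{\omega_j^+,\omega\}$. Passing to the limit, and then using convexity and stability, we get
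$$\langle\omega,\omega\rangle\le\int\big(g(u)-g(v)\big)\omega\le\int g'_-(u)\,\omega^2\le\langle\omega,\omega\rangle .$$
Equality holds throughout, so $g$ is affine on $[v(x),u(x)]$ for a.e. $x$. Consequently $g'_-(u)\le g'_-(1+\sup v)$ a.e. This contradicts the unboundedness of $f'_-(u)$. ∎
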